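\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{ass}[1]{\par\medskip\noindent{\bf #1}\quad\itshape}{\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathsf X}
\newcommand{\W}{\mathsf W}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\title{Exponential Mixing Through Asymptotic Coupling:\\ A Necessary and Sufficient Condition}
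\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterise the Markov chains with a Lyapunov function that have a Wasserstein spectral gap. Apart from regularity and accessibility, a coupling only has to contract infinitesimally, on logarithmic average over one invariant measure. For smooth parabolic stochastic PDEs, it suffices that, with positive probability, the linearisation along a stationary solution can be steered towards zero through the noise. No rate and no bound on the control are required. This condition is necessary for a spectral gap in finite dimensions, and necessary for exponential mixing when the noise is hypoelliptic inside an invariant subspace. We obtain sharp criteria for the Swift--Hohenberg equation driven by one Brownian motion, and for the 2D Navier--Stokes equations with any finite symmetric set of forced modes.
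\end{abstract}

\tableofcontents

\section{Introduction}

We study how fast the solutions of
\begin{equation}\label{e:basic}
dx=Ax\,dt+F(x)\,dt+Q\,d\omega(t)
\end{equation}
forget their initial condition. Here $x$ takes values in a Hilbert space $H$, $\omega$ is a Wiener process, and the range of $Q$ may be very small.

Building on the coupling arguments of \cite{KS01,Mat02}, Hairer \cite{Hai02} showed that \eqref{e:basic} is exponentially mixing if it has a Lyapunov function and a \emph{binding}. This is a feedback which, added to the noise of a second solution, drives it towards the first. The two solutions must approach each other exponentially fast, for all initial conditions and almost every noise, and the feedback must be bounded by a power of their distance. Informally, the noise has to reach all the determining modes. Our aim is to turn this principle into an exact criterion.

Three lines of work have developed since. The first keeps the binding and simplifies its use. It led to the weak Harris theorem \cite{HMS11} and to the generalised couplings of \cite{BKS20}; see also \cite{Shi15} for bounded noise. The contraction is assumed there for all pairs of nearby points.

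The second inverts the derivative of the solution with respect to the noise. Hairer and Mattingly \cite{HM06,HM08,HM11} used quantitative bounds on the Malliavin matrix. For bounded noise, it was found in \cite{KNS20} that density of the range of this derivative is enough. Liu and Lu \cite{LL26} recently proved a criterion of this qualitative kind for white noise; see also \cite{LLL26a,LLL26b}. They assume a dense range for every initial condition, which is impossible if the noise preserves a proper closed subspace.

The third leaves the noise alone and assumes negative Lyapunov exponents. It goes back to Le Jan \cite{LeJ87}. Barrientos and Malicet obtain spectral gaps in this way for random maps of compact spaces \cite{BM24}, and of non-compact spaces with a Lyapunov function \cite{BM26}. These are the closest precursors of our abstract theorem. The noise is not used there to remove unstable directions.

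We show that these mechanisms are instances of a single condition. Let $x(t)$ be a stationary solution with law $\mu$, and let $J_n\xi+\cA_nh$ be the value at time $n$ of the solution of
\[
\dot\rho=A\rho+DF(x(t))\rho+Q\dot h,\qquad \rho(0)=\xi .
\]
For parabolic equations, the condition is
\begin{equation}\label{e:cond}
\text{with positive probability,}\qquad \lim_{n\to\infty}\ \inf_h\,|J_n\xi+\cA_nh|=0\quad\text{for every }\xi\in H.
\end{equation}
The control $h$ may depend on $n$ and on the whole future of the noise, and it may be arbitrarily large. The convergence may be arbitrarily slow. Nothing is asked of the linearisation away from $\mu$. Our results are as follows.
\begin{itemize}
\item Theorem~\ref{t:main} gives necessary and sufficient conditions for a Markov chain with a Lyapunov function to have a Wasserstein spectral gap. The gap implies the exponential mixing bound of \cite{Hai02}.
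\item Theorem~\ref{t:sde} shows that \eqref{e:cond} implies a spectral gap, given a moment bound and accessibility of $\mu$.
\item Theorem~\ref{t:finite} shows that \eqref{e:cond} is necessary for a spectral gap in finite dimensions. Theorem~\ref{t:sub} shows that it is necessary even for exponential mixing if the noise is hypoelliptic inside an invariant subspace. In that class, every sufficient condition for exponential mixing therefore implies ours.
\end{itemize}

We do assume two things that \cite{Hai02} does not, namely H\"older dependence on the initial condition and the existence of $\mu$. Both are necessary for a spectral gap, but they mean that Theorem~\ref{t:main} does not formally contain the theorem of \cite{Hai02}. Similarly, \cite{LL26,LLL26b} allow weaker regularity or moments than Section~\ref{s:sde}. We have not been able to decide whether \eqref{e:cond} is necessary for a spectral gap for every smooth parabolic equation.

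\subsection{A toy model}

For $\nu>0$, consider
\[
dx_1=(x_1-x_1^3)\,dt+d\omega,\qquad dx_2=(\nu-x_1^2-x_2^2)\,x_2\,dt .
\]
The line $\{x_2=0\}$ is invariant and carries an invariant measure $\mu$. On this line the noise does not reach $x_2$, so the dense range criteria do not apply. No binding as in \cite[Sect.~5]{Hai02} exists either. Indeed, a solution started at the origin stays close to it for any given time with positive probability. A second solution bound to it then has a small first component, so its second component cannot decay.

On the other hand, the controls cancel the first component of the linearisation exactly, and the second one evolves like $\exp\int_0^t(\nu-x_1^2)\,ds$. Our results, applied as in Section~\ref{s:SH}, show that the system is exponentially mixing if and only if $\nu<\int x_1^2\,d\mu$.

\medskip
Section~\ref{s:coupl} introduces the coupling, and Section~\ref{s:ass} states the assumptions and derives two estimates from them. The abstract theorem is proved in Section~\ref{s:main} and applied to stochastic differential equations in Section~\ref{s:sde}. Section~\ref{s:ex} contains the examples.

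\section{The Coupling Construction}\label{s:coupl}

\subsection{Notations}

Let $(\X,d)$ be a complete separable metric space with $d\le1$, and let $P$ be a Markov kernel on $\X$ with $n$-step transition probabilities $P^n_x$. For a continuous cost $c\ge0$, we write $W_c(\nu,\nu')$ for the infimum of $\E\,c(X,Y)$ over all couplings $(X,Y)$ of $\nu$ and $\nu'$. If $\alpha\in(0,1]$, then $W_{d^\alpha}$ is a metric. It is bounded above by the total variation distance, and below by the norm $\|\cdot\|_{\rm L}$ dual to $\sup|g|+\mathrm{Lip}(g)$.

Optimal couplings exist and can be chosen measurably \cite[Cor.~5.22]{Vil09}. Hence, for every coupling $\pi$ of $\nu$ and $\nu'$,
\begin{equation}\label{e:convex}
W_c(\nu P^n,\nu'P^n)\le\int W_c(P^n_x,P^n_y)\,\pi(dx,dy).
\end{equation}

\subsection{Definition of the coupling}

The \emph{coupled chain} $(X_k,Y_k)$ is the Markov chain on $\X\times\X$ whose step from $(y,z)$ is a $W_d$-optimal coupling of $P_y$ and $P_z$. Let $\cF_k$ be its filtration and put $d_k=d(X_k,Y_k)$. Then
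\begin{equation}\label{e:r}
\E[d_{k+1}\mid\cF_k]=r(X_k,Y_k)\,d_k,\qquad r(y,z)=\frac{W_d(P_y,P_z)}{d(y,z)},
\end{equation}
with $r=0$ on the diagonal. The best infinitesimal contraction that a coupling can achieve at $x$ in $N$ steps is
\[
\kappa_{N,\alpha}(x)=\limsup_{y,z\to x,\ y\ne z}\frac{W_{d^\alpha}(P^N_y,P^N_z)}{d(y,z)^\alpha},
\]
with the value $0$ at isolated points. This function is upper semicontinuous. Note that $1-\kappa_{1,1}$ is a local form of Ollivier's coarse Ricci curvature \cite{Oll09}.

\section{Assumptions on the Coupling}\label{s:ass}

\subsection{Lyapunov structure}

The following assumption is in force throughout.

\begin{ass}{A1}
There are a continuous $V\colon\X\to[1,\infty)$, $a\in(0,1)$ and $b\ge1$ with $PV\le aV+b$.
\end{ass}

With $\bar b=b/(1-a)$, we get $P^nV\le a^nV+\bar b$, and $\mu(V)\le\bar b$ for every invariant probability measure $\mu$. Put $\tilde V(x,y)=V(x)+V(y)$ and $U=\tilde V^{1/2}$. For any coupling $(X_n,Y_n)$ of $P^n_x$ and $P^n_y$, the variable $U_n=U(X_n,Y_n)$ satisfies
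\begin{equation}\label{e:U}
(\E U_n^2)^{1/2}\le\bar a^nU(x,y)+b_*,\qquad \bar a=\sqrt a,\quad b_*=\frac{\sqrt{2b}}{1-\bar a}.
\end{equation}

\begin{definition}
The kernel $P$ is \emph{exponentially mixing} if there are a probability measure $\mu$ and $C,\gamma>0$ with $\|P^n_x-\mu\|_{\rm L}\le Ce^{-\gamma n}V(x)$ for all $n$ and $x$. It has a \emph{spectral gap} if there are $\alpha,\theta\in(0,1]$ and $C,\gamma>0$ such that, for all $n,x,y$,
\begin{equation}\label{e:gap}
W_{d^\alpha\tilde V^\theta}(P^n_x,P^n_y)\le Ce^{-\gamma n}\,d(x,y)^\alpha\,\tilde V(x,y)^\theta .
\end{equation}
\end{definition}

The next assumption is just the case $n=1$ of \eqref{e:gap}. It involves no contraction.

\begin{ass}{A2}
There are $\beta,\theta\in(0,1]$ and $C_0\ge1$ with $W_{d^\beta\tilde V^\theta}(P_x,P_y)\le C_0\,d(x,y)^\beta\tilde V(x,y)^\theta$ for all $x,y$.
\end{ass}

By \eqref{e:convex}, the same bound holds for $P^n$ with the constant $C_0^n$. By H\"older's inequality, A2 remains true if $\beta$ is decreased. By Jensen's inequality, it remains true if $(\beta,\theta)$ is replaced by $(t\beta,t\theta)$ with $t\in(0,1]$. It also implies that $P$ is Feller.

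\subsection{Binding property}

A point $x$ is \emph{accessible} if, for all $K,\delta>0$, there is an $n$ with $\inf_{V(y)\le K}P^n_y(B(x,\delta))>0$. The set $\Gamma$ of accessible points is closed. If $P$ is Feller, it is also invariant, because $y\mapsto P_y(O)$ is lower semicontinuous for open $O$. A chain started in $\{V\le K\}$ lies in $\{V\le2K+2\bar b\}$ at any given time with probability at least $1/2$. So every sufficiently large $n$ works in the definition, and $P^N$ has the same accessible points as $P$.

\begin{ass}{A3}
There is an invariant probability measure $\mu$ with $\mu(\Gamma)=1$.
\end{ass}

\begin{ass}{A4}
For this $\mu$, there are $N\ge1$ and $\alpha\in(0,1]$ such that $\int\log\kappa_{N,\alpha}\,d\mu\in[-\infty,0)$.
\end{ass}

Assume A1--A4 for the rest of this section. Since $\kappa_{N,t\alpha}\le\kappa_{N,\alpha}^t$ for $t\le1$, we may take $\alpha=\beta$. Replacing $d$, $V$, $P$ by $d^\beta$, $V^\theta$, $P^N$, we may further suppose that
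\begin{equation}\label{e:norm}
\alpha=\beta=\theta=N=1 .
\end{equation}
In particular $r\le C_0U^2$. Fix $\gamma>0$ with $\int\log\kappa_{1,1}\,d\mu<-4\gamma$, and set
\[
\eps=\gamma\big/\bigl(b_*+(1-\bar a)^{-1}\bigr).
\]
We first convert A4 into a bound that holds for all pairs of points.

\begin{lemma}\label{l:maj}
There are $j\ge1$ and a bounded Lipschitz function $g$ with $\mu(g)\le-4\gamma$ such that $s=\max\{\log r,-3j\}$ satisfies
\begin{equation}\label{e:s}
s(y,z)\le g(y)+j\,d(y,z)+\eps U(y,z),\qquad s(y,z)\le\log\bigl(C_0U(y,z)^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The function $u=\log r-\eps U$ is bounded above, since $r\le C_0U^2$. Put
\[
g_j(x)=\sup_{y,z}\bigl\{\max\{u(y,z),-j\}-j\,d(x,y)-j\,d(x,z)\bigr\}.
\]
These functions are Lipschitz, bounded above uniformly in $j$, decreasing in $j$, and $g_j\ge-3j$. Treating separately the pairs inside and outside a small ball around $x$, we see that $\lim_jg_j\le\log\kappa_{1,1}$. By monotone convergence, $\mu(g_j)\le-4\gamma$ for some $j$, and we take $g=g_j$. The choice $x=y$ in the supremum gives the first bound. The second is clear.
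\end{proof}

Along the coupled chain, put $\Sigma_k=\sum_{i<k}s(X_i,Y_i)$. If $d_0>0$, then by \eqref{e:r},
\begin{equation}\label{e:M}
M_k=e^{-\Sigma_k}d_k/d_0\quad\text{is a nonnegative supermartingale with }M_0=1 .
\end{equation}
Our first estimate is convergence without a rate. The last step of its proof is the lower bound technique of \cite{LS06}.

\begin{proposition}\label{p:conv}
For every $K\ge1$, the quantity
\[
\Delta_n(K)=\sup\{W_d(\nu P^n,\nu'P^n):\ \nu(V),\nu'(V)\le K\}
\]
tends to $0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Some ergodic component of $\mu$ is carried by $\Gamma$ and gives $g$ a mean of at most $-4\gamma$. By Birkhoff's theorem, there is $x_*\in\Gamma$ such that the chain started at $x_*$ satisfies $\limsup k^{-1}\sum_{i<k}g(X_i)\le-4\gamma$ almost surely. We claim that
\begin{equation}\label{e:equi}
\lim_{y\to x_*}\ \sup_k\,W_d(P^k_{x_*},P^k_y)=0 .
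\end{equation}
Start the coupled chain at $(x_*,y)$, where $y\ne x_*$ and $V(y)\le V(x_*)+1$. The increments of the martingale $m_k=\sum_{i<k}(U_{i+1}-\E[U_{i+1}\mid\cF_i])$ have variance at most some $\sigma^2$ independent of $y$. The H\'ajek--R\'enyi inequality shows that the event $\{m_k>L+k\text{ for some }k\}$ has probability at most $\sum_{k\ge1}\sigma^2(L+k)^{-2}\le\sigma^2/L$. Summing the inequalities $\E[U_{i+1}\mid\cF_i]\le\bar aU_i+\sqrt{2b}$ gives
\[
\sum_{i<k}U_i\le b_*k+\frac{U_0+m_k}{1-\bar a}.
\]
Given $\eta>0$, there is therefore an $L$ independent of $y$ such that, with probability at least $1-3\eta$, we have for all $k$
\[
\sum_{i<k}g(X_i)\le L-3\gamma k,\qquad \eps\sum_{i<k}U_i\le L+\gamma k,\qquad M_k\le1/\eta .
\]
On this event, if $d_i\le\gamma/j$ for all $i<k$, then $\Sigma_k\le2L$ by \eqref{e:s}, and so $d_k\le d_0e^{2L}/\eta$. For small $d_0$, induction gives $d_k\le\min\{\gamma/j,\eta\}$ for all $k$. Thus $\E d_k\le4\eta$, which proves \eqref{e:equi}.

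Now put $\Delta=\limsup_n\Delta_n(\bar b+1)$. By A1, $\limsup_n\Delta_n(K)\le\Delta$ for every $K$. Given $\eta>0$, choose $\delta$ such that the supremum in \eqref{e:equi} is at most $\eta$ on $B(x_*,\delta)$. Since $x_*$ is accessible, there are $m$ and $p\in(0,1/2]$ such that every $\nu$ with $\nu(V)\le\bar b+1$ has a decomposition
\[
\nu P^m=p\nu_1+(1-p)\nu_2
\]
into probability measures, with $\nu_1(B(x_*,\delta))=1$ and $\nu_2(V)\le4\bar b+2$. Hence $\Delta\le2\eta p+(1-p)\Delta$, so that $\Delta\le2\eta$.
\end{proof}

The second estimate is a contraction for all nearby pairs. We use a weight of the type introduced in \cite{HM11b}, with a coefficient proportional to the H\"older exponent.

\begin{proposition}\label{p:loc}
There are $n\ge1$, $\alpha\in(0,1/2)$, $c,\delta>0$ and $\rho<1$ such that the cost $D=d^\alpha(1+\alpha cU)$ satisfies $W_D(P^n_x,P^n_y)\le\rho D(x,y)$ whenever $d(x,y)\le\delta$.
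\end{proposition}

\begin{proof}
Put $c_0=\gamma/(4b_*)$ and $K=\max\{8b_*,\,16c_0^{-1}\log C_0\}$. Let $c=c_0n$, where $n\ge K$ is so large that $c\ge24$, $\bar a^n\le\min\{1/8,b_*/K\}$, and
\begin{equation}\label{e:avg}
\sum_{k<n}P^kg(x)\le-3\gamma n\qquad\text{whenever }V(x)\le K^2 .
\end{equation}
This is possible by Proposition~\ref{p:conv} with $\nu'=\mu$. Below, $\alpha$ is small in a way that does not depend on $(x,y)$. We assume $x\ne y$, and write $U=U(x,y)$ and $\varrho=d(X_n,Y_n)/d(x,y)$.

\emph{The case $U>K$.} By A2 there is a coupling with $\E[\varrho U_n^2]\le C_0^nU^2$. Since $U^{2\alpha}\le1+2\alpha U$, we have for small $\alpha$
\[
\E\varrho^\alpha\le C_0^{n\alpha}U^{2\alpha}\le1+2\alpha n\log C_0+3\alpha U\le1+\alpha cU/4 .
\]
By \eqref{e:U}, $\E U_n\le U/4$. The inequalities of H\"older and Jensen then give, for small $\alpha$,
\[
\E[\varrho^\alpha U_n]\le\bigl(\E[\varrho U_n^2]\bigr)^\alpha(\E U_n)^{1-2\alpha}\le C_0^{n\alpha}4^{2\alpha-1}U\le U/2 .
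\]
Therefore
\[
\frac{\E D(X_n,Y_n)}{D(x,y)}\le\frac{1+3\alpha cU/4}{1+\alpha cU}\le\frac{1+3\alpha c/4}{1+\alpha c}<1 .
\]

\emph{The case $U\le K$.} We use the coupled chain. For $k\le n$, the second bound in \eqref{e:s} and the inequality of the means give
\begin{equation}\label{e:expmom}
\E e^{\Sigma_k/n}\le\frac1n\sum_{i<n}C_0\E U_i^2\le C_1:=C_0(K+b_*)^2 .
\end{equation}
By \eqref{e:M} and H\"older's inequality, for $t\in(0,1)$,
\begin{equation}\label{e:holder}
\E(d_k/d_0)^t\le\bigl(\E e^{t\Sigma_k/(1-t)}\bigr)^{1-t}.
\end{equation}
Taking $t=1/(n+1)$, we get $\E d_k\le C_1d_0^{1/(n+1)}$. Choose $\delta$ such that $j\,\E d_k\le\gamma$ whenever $d_0\le\delta$ and $k\le n$. Since $n\ge K$, \eqref{e:U} gives $\eps\sum_{k<n}\E U_k\le\gamma n$. Together with \eqref{e:s} and \eqref{e:avg}, this shows that $\E\Sigma_n\le-\gamma n$.

The variable $\Sigma_n$ is at least $-3jn$ and satisfies \eqref{e:expmom}. So $\E e^{t\Sigma_n}=1+t\E\Sigma_n+O(t^2)$ as $t\downarrow0$, uniformly in $(x,y)$. By \eqref{e:holder},
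\[
\E\varrho^\alpha\le1-\alpha\gamma n+O(\alpha^2).
\]
In particular $\E\varrho^{2\alpha}\le1$ for small $\alpha$, so that $\E[\varrho^\alpha U_n]\le(\E U_n^2)^{1/2}\le2b_*$. Since $2cb_*=\gamma n/2$,
\[
\frac{\E D(X_n,Y_n)}{D(x,y)}\le1-\alpha\gamma n/2+O(\alpha^2),
\]
which is smaller than $1$ for small $\alpha$.
\end{proof}

\section{An Exponential Mixing Result}\label{s:main}

\begin{theorem}\label{t:main}
Let $P$ satisfy A1. Then $P$ has a spectral gap if and only if it satisfies A2, A3 and A4.
\end{theorem}

\begin{corollary}\label{c:main}
Under A1--A4, the measure $\mu$ is the only invariant probability measure, and there are $C,\gamma>0$ with $\|P^n_x-\mu\|_{\rm L}\le Ce^{-\gamma n}V(x)$ for all $n$ and $x$.
\end{corollary}

\begin{proof}[Proof of the corollary]
Integrate \eqref{e:gap} against an invariant measure in the variable $y$, and use \eqref{e:convex} and $\mu(V)\le\bar b$.
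\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume A2--A4, normalised as in \eqref{e:norm}. With the notation of Proposition~\ref{p:loc}, let
\[
u_k=\sup_{x\ne y}W_D(P^{kn}_x,P^{kn}_y)/D(x,y).
\]
Use a $W_d$-optimal coupling at time $m$, the Cauchy--Schwarz inequality, $2\alpha\le1$ and \eqref{e:U}. This gives
\[
W_D(P^m_x,P^m_y)\le(1+\alpha c)\,W_d(P^m_x,P^m_y)^\alpha\bigl(\bar a^mU(x,y)+b_*\bigr)\le\eta_mU(x,y),
\]
where $\eta_m\to0$. Indeed, on $\{U\le L\}$ the middle factor tends to $0$ uniformly by Proposition~\ref{p:conv}, while on $\{U>L\}$ the last factor is at most $(\bar a^m+b_*/L)U$.

If $d(x,y)>\delta$, then $D\ge\alpha c\delta^\alpha U$. If $d(x,y)\le\delta$, we use Proposition~\ref{p:loc} and \eqref{e:convex}. Altogether,
\[
u_{k+1}\le\max\bigl\{\rho u_k,\ \eta_{(k+1)n}/(\alpha c\delta^\alpha)\bigr\},\qquad u_0=1,
\]
so $u_k\to0$. By \eqref{e:convex} we also have $u_{k+l}\le u_ku_l$, so the decay is exponential.

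The cost $D$ is comparable to $d^\alpha\tilde V^{1/2}$. Undoing the normalisation, we have proved \eqref{e:gap} at times that are multiples of $nN$, with the exponents $(\alpha\beta,\theta/2)$. Since A2 also holds with these exponents, \eqref{e:gap} follows for all times.

Conversely, assume \eqref{e:gap}. Then A2 holds. By \eqref{e:convex},
\[
W_d(P^n_x,P^{n+k}_x)\le Ce^{-\gamma n}(2V(x)+\bar b),
\]
so $P^n_x$ converges. Its limit $\mu$ is invariant because $P$ is Feller. As in the corollary, $P^n_y\to\mu$ uniformly on the sublevel sets of $V$. Testing against $(1-d(x,\cdot)/\delta)_+$ shows that every $x\in\supp\mu$ is accessible, which is A3. Finally $\kappa_{n,\alpha}\le2Ce^{-\gamma n}V$, which gives A4 for large $n$.
\end{proof}

\section{Application to Stochastic Differential Equations}\label{s:sde}

Let $H$ be a separable Hilbert space, with $d(x,y)=|x-y|\wedge1$. Let $\Omega$ be a separable Banach space carrying a centred Gaussian measure $\W$ of full support, with Cameron--Martin space $\cH$. We consider the chain $X_{k+1}=\Phi(X_k,\omega_k)$, where the $\omega_k$ are independent with law $\W$. For \eqref{e:basic}, $\Phi$ is the solution map at time $1$. Put
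\[
\Lambda(x,\omega)=1\vee\sup_{y\ne x}\frac{d(\Phi(x,\omega),\Phi(y,\omega))}{d(x,y)} .
\]

\begin{ass}{B1}
The map $\Phi\colon H\times\Omega\to H$ is of class $C^1$, and A1 holds.
\end{ass}

\begin{ass}{B2}
There are $\beta\in(0,1]$ and $C$ with $\E[\Lambda(x,\omega)^\beta\,V(\Phi(x,\omega))]\le CV(x)$ for all $x$.
\end{ass}

We assume B1 and B2 throughout this section. They imply A2 with $\theta=1$: drive both copies with the same noise, and note that their distance is multiplied by at most $\min\{\Lambda(x,\omega),\Lambda(y,\omega)\}$.

Let $\mu$ be an ergodic invariant measure. The map $T(x,\omega)=(\Phi(x,\omega_0),(\omega_{k+1})_k)$ is then ergodic for $\PP=\mu\otimes\W^{\mathbb N}$ \cite[Ch.~I]{Kif86}. Denote by $\Phi^n\colon H\times\Omega^n\to H$ the $n$-step map, and by $J_n\colon H\to H$ and $\cA_n\colon\cH^n\to H$ its two derivatives. The product $\Lambda_n=\prod_{k<n}\Lambda\circ T^k$ bounds the expansion of $d$ under $\Phi^n$, and $\E\Lambda_n(x,\cdot)^\beta\le C^nV(x)$. Define
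\[
p_n(\xi)=\dist(J_n\xi,\Ran\cA_n),\qquad q_n=\inf_G\|J_n+\cA_nG\|,
\]
where $G$ ranges over the bounded operators $H\to\cH^n$ of finite rank. If $J_n$ is compact, approximation by operators of finite rank shows that $q_n=\sup_{|\xi|\le1}p_n(\xi)$. Applying one control after another gives $q_{n+m}\le q_n\cdot q_m\circ T^n$, and $q_n\le\Lambda_n$. By Kingman's theorem,
\[
\lambda(\mu):=\lim_{n\to\infty}\frac1n\log q_n=\inf_n\frac1n\int\log q_n\,d\PP\in[-\infty,\infty)\qquad\PP\text{-a.s.}
\]
This is the top Lyapunov exponent of the part of the linearisation that the noise cannot cancel.

\begin{theorem}\label{t:sde}
Assume B1 and B2, and let $\mu$ be an ergodic invariant measure with $\mu(\Gamma)=1$. If $\lambda(\mu)<0$, then the chain has a spectral gap and is exponentially mixing. Moreover, $\lambda(\mu)<0$ if and only if $\PP(\limsup_nq_n<1)>0$. If $J_1$ is compact, this is also equivalent to \eqref{e:cond}.
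\end{theorem}

\begin{remark}
Taking $G=0$ shows that $\lambda(\mu)$ is at most the usual top Lyapunov exponent. If $J_1$ is compact and $\cA_1$ has dense range, then $\lambda(\mu)=-\infty$. Suppose finally that there is a binding whose feedback is $O(|x-y|)$ and which gives $|x_n-y_n|\le C_n|x_0-y_0|$, with random constants $C_n\to0$. Letting $y_0\to x_0$, we get $p_n(\xi)\le C_n|\xi|$, and hence \eqref{e:cond}. The linearisation in \eqref{e:cond} cannot be replaced by the equation itself, as $\dot x=-x^3$ shows.
\end{remark}

\subsection{Properties of the exponent}

The next lemma explains why no rate is needed. Part (a) is a subadditive version of a result of Kesten \cite{Kes75}.

\begin{lemma}\label{l:exp}
Write $\lambda=\lambda(\mu)$.
\begin{itemize}
\item[(a)] If $\PP(\limsup_nq_n<1)>0$, then $\lambda<0$.
\item[(b)] If $J_1$ is compact and \eqref{e:cond} holds, then $\lambda<0$.
\item[(c)] If $J_1$ is compact and $\lambda>-\infty$, there is a unit vector $e$ such that $\limsup_n\frac1n\log p_n(e)\ge\lambda$ with positive probability.
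\end{itemize}
\end{lemma}

\begin{proof}
(a) For some $N$ and $\vartheta<1$, the event $E=\{q_n\le\vartheta\text{ for all }n\ge N\}$ has positive probability. Let $t_k$ be the time of the $kN$-th visit of the $T$-orbit to $E$. Then $t_{k+1}-t_k\ge N$, so $q_{t_k}\le q_{t_1}\vartheta^{k-1}$. Since $t_k/k\to N/\PP(E)$, we obtain $\lambda\le\PP(E)N^{-1}\log\vartheta<0$.

(b) We have
\begin{equation}\label{e:pn}
p_{n+1}(\xi)\le(p_n\circ T)(J_1\xi).
\end{equation}
With positive probability, the seminorms $p_n\circ T$ tend to $0$ pointwise. By the Banach--Steinhaus theorem, they then tend to $0$ uniformly on compact sets. Hence $q_{n+1}\to0$, and (a) applies.

(c) Let $\pi_k$ be the projection onto the first $k$ vectors of an orthonormal basis $(e_i)$. The norms $\|(1-\pi_k)J_1\|\le\Lambda$ decrease to $0$. So for some $k$, the function $\tau=\|(1-\pi_k)J_1\|$ satisfies $\int\log(2\tau)\,d\PP<\lambda$. By \eqref{e:pn},
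\[
q_{n+1}\le\Lambda\sum_{i\le k}p_n(e_i)\circ T+\tau\,q_n\circ T .
\]
If (c) fails, the first term is almost surely $o(q_{n+1})$, so $q_{n+1}\le2\tau\,q_n\circ T$ for large $n$. We always have $q_{n+1}\le\Lambda\,q_n\circ T$, and the integrals $I_n=\int\log q_n\,d\PP$ are finite. Fatou's lemma gives $\limsup(I_{n+1}-I_n)\le\int\log(2\tau)\,d\PP<\lambda$. This contradicts $I_n/n\to\lambda$.
\end{proof}

\subsection{The binding construction}

We now replace the unbounded and anticipating controls by finitely many fixed operators, one of which is picked at random. Finite rank compensation on compact sets is also used in \cite{KNS20,LL26}. The random choice means that only constant shifts of the noise occur.

\begin{lemma}\label{l:bind}
Let $N\ge1$ and $\ell_0>\int\log q_N\,d\PP$. There are finite rank operators $G_0=0,G_1,\dots,G_m\colon H\to\cH^N$, a Lipschitz partition of unity $\varphi_0,\dots,\varphi_m$ on $H\times\Omega^N$, and constants $R_1,\dots,R_m,\delta,C>0$ with the following properties. Put $R_0=\Lambda_N$. Given $(x,\omega)$, let $I$ take the value $i$ with probability $\varphi_i(x,\omega)$.
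\begin{itemize}
\item[(a)] If $(x,\omega)$ has law $\mu\otimes\W^N$, then $R_I\ge q_N$ and $\E\log R_I<\ell_0$.
\item[(b)] If $i\ge1$, $\varphi_i(x,\omega)>0$ and $y,z\in B(x,\delta)$, then
\[
|\Phi^N(z,\omega+G_i(z-y))-\Phi^N(y,\omega)|\le R_i|z-y| .
\]
\item[(c)] If $x,\xi\in H$ and $\omega$ has law $\W^N$, then the law of $\omega+G_I\xi$ is within $C|\xi|$ of $\W^N$ in total variation.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(G_i,R_i)_{i\ge1}$ enumerate the pairs made of an element of a countable dense set of finite rank operators and a positive rational number. The sets $O_i=\{\|J_N+\cA_NG_i\|<R_i\}$ are open. Let $f_m$ be the minimum of $\Lambda_N$ and of those $R_i$, $1\le i\le m$, for which $(x,\omega)\in O_i$. Then $f_m$ decreases to $q_N$, so $\int\log f_m\,d\PP<\ell_0$ for some $m$. By inner regularity, there are disjoint compact sets $F_i\subset O_i\cap\{f_m=R_i\}$ with
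\[
\sum_{i=1}^m\PP(F_i)\log R_i+\int_{(\bigcup F_i)^c}\log\Lambda_N\,d\PP<\ell_0 .
\]
Put $\varphi_i=(1-\dist(\cdot,F_i)/t)_+$ for $1\le i\le m$, and $\varphi_0=1-\sum_{i\ge1}\varphi_i$. For small $t$, the $2t$-neighbourhoods of the $F_i$ are disjoint and contained in the $O_i$, and (a) holds by dominated convergence. For small $\delta$, the segment from $(y,\omega)$ to $(z,\omega+G_i(z-y))$ lies in $O_i$, which gives (b).

For (c), put $h_i=G_i\xi$ and let $\W^N_h$ be the translate of $\W^N$ by $h$. The law in question is $\sum_i\varphi_i(x,\cdot-h_i)\,\W^N_{h_i}$. The $\varphi_i$ are Lipschitz, and $\|\W^N_h-\W^N\|\le|h|_{\cH^N}$ by the Cameron--Martin formula and Pinsker's inequality. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sde}]
If $\lambda(\mu)<0$, then $q_n\to0$ almost surely. Together with Lemma~\ref{l:exp}, this proves the equivalences. By Theorem~\ref{t:main}, it remains to verify A4.

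Choose $N$ with $\int\log q_N\,d\PP<0$, and apply Lemma~\ref{l:bind} with $\ell_0=0$. Since $\E\log R_I<0$ and $\E R_I^\beta<\infty$, we have $\E R_I^\alpha<1$ for some $\alpha\in(0,\beta)$. Fix $x$, let $y,z$ be close to $x$, and put $\xi=z-y$. By (c) and the triangle inequality,
\[
W_{d^\alpha}(P^N_y,P^N_z)\le C|\xi|+\E\,d\bigl(\Phi^N(y,\omega),\Phi^N(z,\omega+G_I\xi)\bigr)^\alpha .
\]
Divide by $|\xi|^\alpha$ and let $y,z\to x$. The first term vanishes in the limit. On $\{I\ge1\}$, the quotient of the distance by $|\xi|$ is at most $R_I$, by (b). On $\{I=0\}$, it is at most $\Lambda_N(y,\omega)$, so it is bounded in $L^\beta$, and its upper limit is at most $\|J_N(x,\omega)\|\le R_0$. By uniform integrability,
\[
\kappa_{N,\alpha}(x)\le\E[R_I^\alpha\mid x].
\]
Jensen's inequality gives $\int\log\kappa_{N,\alpha}\,d\mu\le\log\E R_I^\alpha<0$.
\end{proof}

\subsection{Necessity of the condition}

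The first converse covers smooth stochastic differential equations in $\R^m$ that satisfy B1 and B2, however degenerate their noise.

\begin{theorem}\label{t:finite}
Assume B1 and B2, with $\dim H<\infty$ and $J_1$ invertible everywhere. Then the chain has a spectral gap if and only if there is an ergodic invariant measure $\mu$ with $\mu(\Gamma)=1$ and $\lambda(\mu)<0$.
\end{theorem}

\begin{proof}
Assume \eqref{e:gap}. By Theorem~\ref{t:main}, there is a unique invariant measure $\mu$, and $\mu(\Gamma)=1$. Let $r_*$ be the largest rank of $\cA_n(x,\omega)$ over all $n$, $x\in\supp\mu$ and $\omega\in\Omega^n$. For $x\in\supp\mu$, let $E_n(x)$ be the open set of $\omega\in\Omega^n$ at which the rank equals $r_*$.

For some $l$, the event that $\cA_l$ has rank $r_*$ is nonempty and relatively open in $\supp\mu\times\Omega^l$, so it has positive probability. Almost every $T$-orbit visits this event, say at time $k$. Since $J_1$ is invertible, the rank of $\cA_n$ is at least that of $\cA_l\circ T^k$ for $n\ge k+l$. So almost surely $\omega\in E_n(x)$ for all large $n$.

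We claim that, for $x\in\supp\mu$ and every unit vector $e$,
\begin{equation}\label{e:lower}
\liminf_{t\downarrow0}t^{-\alpha}W_{d^\alpha}(P^n_x,P^n_{x+te})\ge\E\bigl[p_n(e)^\alpha\,;\,E_n(x)\bigr].
\end{equation}
By the constant rank theorem, $\Phi^n(x,\cdot)$ maps a neighbourhood of each point of $E_n(x)$ onto an embedded $C^1$ submanifold with tangent spaces $\Ran\cA_n$. Split a compact set $F\subset E_n(x)$ into finitely many Borel sets $F_i$, such that $\overline F_i$ lies in one such neighbourhood, with image $M_i$. Let $N_i$ be the $\delta$-neighbourhood of the compact set $\Phi^n(x,\overline F_i)\subset M_i$. Then
\[
\eta(\delta):=\sum_iP^n_x(N_i\setminus M_i)\to0\qquad\text{as }\delta\to0 .
\]
Every coupling of $P^n_x$ and $P^n_{x+te}$ can be realised as $(X,Y)$ with $Y=\Phi^n(x+te,\omega)$. If $\omega\in F_i$ and $X\notin N_i\setminus M_i$, then
\[
|X-Y|\ge\dist(Y,M_i\cup N_i^c)=t\,p_n(e)+o(t),
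\]
where the error term depends on $\omega$ but not on the coupling. For every $L$, the left-hand side of \eqref{e:lower} is thus at least $\E[p_n(e)^\alpha\wedge L\,;F]-L\eta(\delta)$. Letting $\delta\to0$, then $L\to\infty$, and exhausting $E_n(x)$ by compact sets, we obtain \eqref{e:lower}.

By \eqref{e:gap}, the right-hand side of \eqref{e:lower} is at most $2Ce^{-\gamma n}V(x)$. By the Borel--Cantelli lemma, $p_n(e)$ decays exponentially almost surely, for every $e$. Lemma~\ref{l:exp}(c) gives $\lambda(\mu)<0$. The other implication is Theorem~\ref{t:sde}.
\end{proof}

For stochastic PDEs, the usual obstruction to hypoellipticity is a symmetry. In this situation we can deduce $\lambda(\mu)<0$ from exponential mixing alone.

\begin{ass}{B3}
There is a closed subspace $\cS\subset H$ with $\Phi(\cS\times\Omega)\subset\cS$ and $\mu(\cS)=1$, such that $\Ran\cA_1$ is $\PP$-almost surely dense in $\cS$. There is also a function $\Theta\ge1$ with $\log\Theta\in L^1(\PP)$ such that, $\PP$-almost surely, $\|J_1\|+\|\cA_1\|\le\Theta$ and
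\[
|\Phi(x+\xi,\omega+h)-\Phi(x,\omega)-J_1\xi-\cA_1h|\le\Theta\,(|\xi|+|h|_\cH)^2
\]
whenever $|\xi|+|h|_\cH\le1/\Theta$.
\end{ass}

Let $\Pi$ be the orthogonal projection onto $\cS^\perp$. Under B3, we have almost surely $\Pi\cA_n=0$, $\Pi J_n=\Pi J_n\Pi$ and $p_n(\xi)=|\Pi J_n\xi|$. If $J_1$ is compact, $\lambda(\mu)$ is therefore the \emph{transverse Lyapunov exponent}
\[
\lambda_\perp=\lim_{n\to\infty}\frac1n\log\|\Pi J_n\|.
\]

\begin{theorem}\label{t:sub}
Assume B1--B3, with $J_1$ compact and $\mu$ an ergodic invariant measure such that $\mu(\Gamma)=1$. The following are equivalent:
\begin{itemize}
\item[(i)] the chain is exponentially mixing;
\item[(ii)] the chain has a spectral gap;
\item[(iii)] $\lambda_\perp<0$.
\end{itemize}
\end{theorem}

\begin{proof}
It remains to show that (i) implies (iii). Suppose that (i) holds with rate $\gamma$, and that $\lambda=\lambda_\perp\ge0$. We use the binding to keep a perturbed solution in the linear regime for a time $n$, and then compare its distance to $\cS$ with the bound given by (i).

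Choose $N$ with $N^{-1}\int\log q_N\,d\PP<\lambda+\gamma/4$. The map $\Phi^N$ satisfies B3 with $N\prod_{k<N}(3\Theta\circ T^k)^3$ in place of $\Theta$. By (i), $\mu$ is also ergodic for $P^N$. Replacing $\Phi,\lambda,\gamma$ by $\Phi^N,N\lambda,N\gamma$, we may assume that $N=1$.

Apply Lemma~\ref{l:bind} with $\ell_0=\lambda+\gamma/4$. Let $X_k$ be the stationary chain, and draw $I_k$ from $(X_k,\omega_k)$ using independent uniform variables. The resulting sequence is stationary and ergodic. Put $\ell=\E\log R_{I_0}$, so that $\lambda\le\ell<\lambda+\gamma/4$. By Birkhoff's theorem, almost surely,
\[
Z_k:=\prod_{i<k}R_{I_i}=e^{\ell k+o(k)},\qquad\Theta_k:=\Theta\circ T^k=e^{o(k)}.
\]
Fix a unit vector $e$. For each $n$, put $t_n=\exp(-(\ell+\gamma/2)n)$ and define
\[
Y_0=X_0+t_ne,\qquad Y_{k+1}=\Phi(Y_k,\omega_k+h_k),\qquad\xi_k=Y_k-X_k,
\]
where $h_k=G_{I_k}\xi_k$ if $|\xi_k|\le e^{-\gamma n/3}$, and $h_k=0$ otherwise.

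By Lemma~\ref{l:bind}(c), the law of $Y_n$ given $X_0$ is within $Cne^{-\gamma n/3}$ of $P^n_{Y_0}$ in total variation. Apply (i) to the function $|\Pi x|\wedge1$, which vanishes $\mu$-almost everywhere. Given $X_0$, the event $\{|\Pi Y_n|>e^{-3\gamma n/4}\}$ then has probability at most
\[
CV(Y_0)e^{-\gamma n/4}+Cne^{-\gamma n/3}.
\]
This is summable in $n$. So almost surely,
\begin{equation}\label{e:small}
|\Pi\xi_n|=|\Pi Y_n|\le e^{-3\gamma n/4}\qquad\text{for all large }n .
\end{equation}

Since $\ell\ge0$, almost surely for large $n$ we have $t_nZ_k\le e^{-\gamma n/3}<\delta$ for all $k\le n$. Induction on $k$, using Lemma~\ref{l:bind}(b) if $I_k\ge1$ and the definition of $\Lambda$ if $I_k=0$, gives $|\xi_k|\le t_nZ_k$. For large $n$, the Taylor bound of B3 therefore applies at every step $k<n$, and
\[
|\Pi\xi_{k+1}-\Pi J_1(X_k,\omega_k)\Pi\xi_k|\le C\Theta_kt_n^2Z_k^2 .
\]
Now $\|\Pi J_1(X_k,\omega_k)\|\le R_{I_k}$, and $R_{I_k}$ is bounded below by a positive constant. Hence
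\[
|\Pi\xi_n-t_n\Pi J_ne|\le C\sum_{k<n}\frac{Z_n}{Z_{k+1}}\Theta_kt_n^2Z_k^2\le t_n^2e^{2\ell n+o(n)}=e^{-\gamma n+o(n)}.
\]
Together with \eqref{e:small}, this gives $p_n(e)\le2e^{(\ell-\gamma/4)n}$ for large $n$, almost surely. Since $\ell-\gamma/4<\lambda$ and $e$ is arbitrary, this contradicts Lemma~\ref{l:exp}(c).
\end{proof}

\section{Examples}\label{s:ex}

The sign of a transverse exponent is known to decide between attraction to an invariant set and non-uniqueness of the invariant measure in several models; see \cite{CZH21,HS26} and the references there. Theorem~\ref{t:sub} settles the corresponding question for exponential mixing, including the critical case $\lambda_\perp=0$.

In both examples below, $\Omega=C_0([0,1],\R^m)$ and the sublevel sets of $V$ are bounded. By standard parabolic theory, $\Phi$ is smooth and maps bounded sets to relatively compact sets. In particular, $J_1$ is compact, and the measures $P_y$ with $V(y)\le K$ form a tight family.

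This gives a simple test for accessibility. Suppose that, for every compact $F\subset H$ and every $\delta>0$, there is an $n$ such that each $y\in F$ can be steered into $B(x,\delta)$ at time $n$. Then $x$ is accessible. Indeed, $y\mapsto P^n_y(B(x,\delta))$ is positive and lower semicontinuous on $F$, and hence bounded away from zero there.

\subsection{The Ginzburg--Landau and Swift--Hohenberg equations}\label{s:SH}

On a circle of arbitrary length, consider
\begin{equation}\label{e:SH}
du=(Au-u^3)\,dt+\sigma\,d\omega(t),\qquad A=1+\partial_x^2\quad\text{or}\quad A=\nu-(1+\partial_x^2)^2 ,
\end{equation}
where $\sigma>0$, $\nu\in\R$, and $\omega$ is a single real Brownian motion. Take $H=L^2$ and $V=1+|u|^2$. Let $a_0$ be the eigenvalue of $A$ on the constants, and let $a_*$ be its largest eigenvalue on functions of mean zero. The space $\cS$ of constants is invariant, and it carries the ergodic invariant measure
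\[
\mu(dc)\propto\exp\bigl(\sigma^{-2}(a_0c^2-c^4/2)\bigr)\,dc .
\]
For the Swift--Hohenberg equation, Bianchi, Bl\"omker and Yang \cite{BBY16} showed that such a noise collapses the random attractor near the bifurcation, and they left the question of mixing open. On the circle, the answer is as follows.

\begin{theorem}
Equation \eqref{e:SH} is exponentially mixing if and only if $3\int c^2\,\mu(dc)>a_*$. In this case it has a spectral gap.
\end{theorem}

\begin{proof}
It\^o's formula gives A1. Since $u\mapsto u^3$ is increasing, $\Lambda$ is bounded, so B2 holds.

Write $u=c+w$, where $c$ is the mean of $u$. Pointwise we have $w((c+w)^3-c^3)\ge\frac34c^2w^2$, and so
\[
\frac d{dt}|w|^2\le2\Bigl(a_*-\frac34c^2\Bigr)|w|^2 .
\]
A suitable $\omega$ makes $c$ follow any prescribed continuous path from its initial value. Hold $c$ at a large value for a long time, and then move it to any given value in unit time. This shows that every constant is accessible.

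Along a solution $c(t)\in\cS$, we have $J_n=\exp(nA-3\int_0^nc^2\,dt)$ and $\Ran\cA_1=\cS$. Let $\rho$ be the difference between a solution with data $(c(0)+\xi,\omega+h)$ and $c$. The energy estimate gives
\[
\sup_{t\le1}|\rho|^2+\int_0^1\|\rho\|_{H^1}^2\,dt\le C(|\xi|+|h|_\cH)^2 .
\]
The Taylor remainder solves the linearised equation with source $-3c\rho^2-\rho^3$. Since $H^1\subset L^\infty$, estimating this source in $L^1([0,1],L^2)$ gives B3 with $\Theta=C(1+\sup_{t\le1}|c(t)|)$. Finally, $\lambda_\perp=a_*-3\int c^2\,d\mu$, and Theorem~\ref{t:sub} applies.
\end{proof}

Since $\int c^2\,d\mu\to\infty$ as $\sigma\to\infty$, one sufficiently strong Brownian motion is enough for any number of unstable modes. For $A=1+\partial_x^2$, integration by parts gives $3\int c^2\,d\mu>1>a_*$ for every $\sigma$. Exponential mixing in this order-preserving case can also be reached by the comparison method of \cite{BS20}.

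\subsection{The Navier--Stokes equations}

On the two-dimensional torus, consider the vorticity equation
\begin{equation}\label{e:NS}
dw=(\nu\Delta w-\mathcal Kw\cdot\nabla w)\,dt+\sum_{k\in\mathcal Z}e_k\,d\omega_k(t).
\end{equation}
Here $\mathcal K$ is the Biot--Savart operator, $(e_k)$ is the real Fourier basis of the space $H$ of mean zero $L^2$ functions, and $\mathcal Z=-\mathcal Z$ is any nonempty finite subset of $\mathbb Z^2\setminus\{0\}$.

If the elements of $\mathcal Z$ are collinear, or all have the same length, let $\cS$ be the span of the forced modes. Otherwise, let $\cS$ be the closed span of the $e_k$ with $k$ in the lattice generated by $\mathcal Z$. We use the following known facts.
\begin{itemize}
\item The space $\cS$ is invariant, and it is the closed span of the modes generated from $\mathcal Z$ by the nonlinearity \cite[Thm.~2.3 and Sect.~4]{HM06}.
\item For every initial condition, almost surely every vector in the kernel of the Malliavin matrix $\cA_1\cA_1^*$ is orthogonal to these modes \cite[Sect.~3]{MP06}. So $\Ran\cA_1$ is almost surely dense in $\cS$ when $w_0\in\cS$.
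\item For small $\eta>0$, the function $V=\exp(\eta|w|^2)$ satisfies $PV\le CV^\vartheta$ for some $\vartheta<1$, and $\E\exp(\eta|w_1|^2+\eta\nu\int_0^1|\nabla w|^2dt)\le CV(w_0)$ \cite[Lemma~4.10]{HM06}.
\end{itemize}
When $\cS=H$, a spectral gap was proved in \cite{HM08}. The next result covers every $\mathcal Z$.

\begin{theorem}
For every $\nu>0$ and every $\mathcal Z$, exactly one invariant measure of \eqref{e:NS} is carried by $\cS$. Equation \eqref{e:NS} is exponentially mixing on $H$ if and only if the transverse exponent $\lambda_\perp$ of this measure is negative. In this case it has a spectral gap.
\end{theorem}

\begin{proof}
The third fact gives A1. Let $\rho$ be the difference between the solutions with data $(w_0+\xi,\omega+h)$ and $(w_0,\omega)$. Since $\|\mathcal K\rho\|_\infty\le C|\nabla\rho|$, the energy estimate gives
\[
\sup_{t\le1}|\rho|^2+\int_0^1|\nabla\rho|^2dt\le\mathcal E\,(|\xi|+|h|_\cH)^2,\qquad\mathcal E=C\exp\Bigl(C\int_0^1|\nabla w|^2dt\Bigr),
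\]
with $C\ge1$. Hence $\Lambda\le\mathcal E$, and B2 holds for small $\beta$. The Taylor remainder solves the linearised equation with source $-\mathcal K\rho\cdot\nabla\rho$, whose $H^{-1}$ norm is at most $C|\rho|\,|\nabla\rho|$. The same energy estimate then gives the bounds in B3, with $\Theta=C\mathcal E^2$. The logarithm of $\Theta$ is integrable by the third fact.

Without forcing, $|w_t|\le e^{-\nu t}|w_0|$, so the origin is accessible. The closed invariant set $\Gamma\cap\cS$ is thus nonempty. By the Krylov--Bogolyubov theorem, it carries an ergodic invariant measure $\mu$. For the restriction of the chain to $\cS$, the second fact gives $q_1=0$ almost surely. So $\mu$ is the only invariant measure on $\cS$, by Theorem~\ref{t:sde}. Theorem~\ref{t:sub} gives the remaining claims.
\end{proof}

\begin{remark}
The proof uses no quantitative bound on the Malliavin matrix. It does not determine the sign of $\lambda_\perp$ at small viscosity when $\cS\ne H$. That question is tied to \cite[Rem.~2.4]{HM06}; for Galerkin truncations, a case with $\lambda_\perp>0$ is given in \cite{HS26}.
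\end{remark}

\begin{thebibliography}{LLL26b}
\small
\bibitem[BBY16]{BBY16} L.~A. Bianchi, D. Bl\"omker, M. Yang. Additive noise destroys the random attractor close to bifurcation. \emph{Nonlinearity} 29 (2016). arXiv:1603.05500.
\bibitem[BKS20]{BKS20} O. Butkovsky, A. Kulik, M. Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem[BM24]{BM24} P.~G. Barrientos, D. Malicet. Mostly contracting random maps. arXiv:2412.03729.
\bibitem[BM26]{BM26} P.~G. Barrientos, D. Malicet. Limit theorems for random matrix products with a simple top Lyapunov exponent. arXiv:2610.12678.
\bibitem[BS20]{BS20} O. Butkovsky, M. Scheutzow. Couplings via comparison principle and exponential ergodicity of SPDEs in the hypoelliptic setting. \emph{Comm. Math. Phys.} 379 (2020).
\bibitem[CZH21]{CZH21} M. Coti Zelati, M. Hairer. A noise-induced transition in the Lorenz system. \emph{Comm. Math. Phys.} 383 (2021).
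\bibitem[Hai02]{Hai02} M. Hairer. Exponential mixing properties of stochastic PDEs through asymptotic coupling. \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem[HM06]{HM06} M. Hairer, J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164 (2006).
\bibitem[HM08]{HM08} M. Hairer, J.~C. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations. \emph{Ann. Probab.} 36 (2008).
\bibitem[HM11a]{HM11} M. Hairer, J.~C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.} 16 (2011).
\bibitem[HM11b]{HM11b} M. Hairer, J.~C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.
\bibitem[HMS11]{HMS11} M. Hairer, J.~C. Mattingly, M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149 (2011).
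\bibitem[HS26]{HS26} M. Hairer, D. Stacy. Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing. arXiv:2607.05097.
\bibitem[Kes75]{Kes75} H. Kesten. Sums of stationary sequences cannot grow slower than linearly. \emph{Proc. Amer. Math. Soc.} 49 (1975).
\bibitem[Kif86]{Kif86} Y. Kifer. \emph{Ergodic Theory of Random Transformations}. Birkh\"auser, 1986.
\bibitem[KNS20]{KNS20} S. Kuksin, V. Nersesyan, A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem[KS01]{KS01} S. Kuksin, A. Shirikyan. A coupling approach to randomly forced nonlinear PDE's.~I. \emph{Comm. Math. Phys.} 221 (2001).
\bibitem[LeJ87]{LeJ87} Y. Le Jan. \'Equilibre statistique pour les produits de diff\'eomorphismes al\'eatoires ind\'ependants. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987).
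\bibitem[LL26]{LL26} R. Liu, K. Lu. Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise. arXiv:2608.28459.
\bibitem[LLL26a]{LLL26a} Z. Lian, R. Liu, K. Lu. Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise. arXiv:2608.18075.
\bibitem[LLL26b]{LLL26b} Q. Lin, R. Liu, K. Lu. Spectral gap for the stochastic primitive equations under degenerate Brownian forcing. arXiv:2610.05814.
\bibitem[LS06]{LS06} A. Lasota, T. Szarek. Lower bound technique in the theory of a stochastic differential equation. \emph{J. Differential Equations} 231 (2006).
\bibitem[Mat02]{Mat02} J.~C. Mattingly. Exponential convergence for the stochastically forced Navier--Stokes equations and other partially dissipative dynamics. \emph{Comm. Math. Phys.} 230 (2002).
\bibitem[MP06]{MP06} J.~C. Mattingly, \'E. Pardoux. Malliavin calculus for the stochastic 2D Navier--Stokes equation. \emph{Comm. Pure Appl. Math.} 59 (2006).
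\bibitem[Oll09]{Oll09} Y. Ollivier. Ricci curvature of Markov chains on metric spaces. \emph{J. Funct. Anal.} 256 (2009).
\bibitem[Shi15]{Shi15} A. Shirikyan. Control and mixing for 2D Navier--Stokes equations with space-time localised noise. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).
\bibitem[Vil09]{Vil09} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
\end{thebibliography}

\end{document}
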